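# Creep law of a domain wall in the two-dimensional random-field Ising model at weak disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two-sided bounds on the velocity $v$ of a driven domain wall in the two-dimensional random-field Ising model with heat-bath dynamics. Overhangs and bulk droplets are allowed, and no elastic approximation is made. At low temperature $T$ and weak disorder $\Delta$, for sample sizes $L$ up to the breakup scale, $T\ln(1/v)$ equals $\Delta^2/H$ up to a factor of order $\kappa^{\pm2}$, where $\kappa=T/\Delta+(\ln L)^{3/4}$. The creep exponent is therefore $\mu=1$. At zero field, the energy barrier exponent and the roughness exponent are $\psi=1$ and $\zeta=1$ in the same sense. Sufficiently weak disorder thus gives the Edwards-Wilkinson exponents, and not the separate universality class suggested by simulations.

## Introduction

A domain wall in a disordered magnet responds to a small driving field by thermally activated jumps. Its velocity is expected to follow the creep law [1,2]

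$$v\sim\exp[-U(H)/T],\qquad U(H)\sim H^{-\mu}.\tag{1}$$

Scaling arguments give $\mu=\psi/(2-\zeta)$, where $L^\psi$ is the barrier and $L^\zeta$ the roughness of a wall segment of length $L$. For the quenched Edwards-Wilkinson (QEW) equation with random-field disorder in two dimensions, all three exponents are predicted to equal 1 [3]. Barriers linear in $L$ were proposed by Villain and by Grinstein and Fernandez [4], and were supported for directed walls by Drossel and Kardar [5]. Recent numerical work continues to use the elastic description [6].

Whether the microscopic random-field Ising model with a driving field (DRFIM) shares these exponents has been unclear. Early simulations did not confirm Eq. (1) [7]. Dong, Zheng and Zhou [8] observed the QEW exponents at strong disorder, but found $\mu\approx0.6$, $\psi\approx0.7$ and $\zeta\approx0.85$ at weak disorder. They proposed a second universality class, associated with the rarity of overhangs. Later simulations with an alternating field also gave barrier exponents well below 1 [9].

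Rigorous work has mainly concerned statics. There is no long-range order [10], and for weak Gaussian fields the two phases break up at sizes $\ln L\sim(J/\Delta)^{4/3}$ [11,12]. Minimizing curves in continuum approximations are studied in Ref. [13]. The dynamical results include upper bounds on bulk relaxation times [14] and the pinning of elastic interfaces at zero temperature [15]. We know of no earlier proof of Eq. (1) for the spin model.

In this paper we prove Eq. (1) for the DRFIM at weak disorder and determine $\mu$, $\psi$ and $\zeta$. The main new step is a pinning argument. If a wall could advance freely, it could also advance when the unexplored fields are slightly lowered. Restoring these fields would then release more free energy than the wall contains.

This argument builds on the insensitivity of finite samples to small changes of the disorder distribution [16], and on the comparison of field and boundary free energies in Ref. [10]. We also use the sign-flip method of Ding and Zhuang [12], the percolation of obstacles as in Ref. [15], and censoring as in Ref. [17].

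## The model

The Hamiltonian is

$$\mathcal H=-J\sum_{\langle xy\rangle}S_xS_y-\sum_x(h_x+H)S_x ,\tag{2}$$

where $S_x=\pm1$, $H\ge0$, and the $h_x$, $x\in\mathbb Z^2$, are independent and uniform on $[-\Delta,\Delta]$. Each spin is updated at rate one by the heat-bath rule at temperature $T=1/\beta$.

A rectangle has the *corner boundary condition* $b$ if the spins next to its left and bottom sides are plus, and those next to its top and right sides are minus. The sample is $Q=\{1,\dots,L\}^2$, $L\geq3$, with this boundary condition. Initially $S_x=+1$ exactly when $x_1+x_2\le L$. The wall has the $(11)$ orientation used in Ref. [8], although here its ends are fixed.

For given disorder, let $\tau$ be the first time at which the thermally averaged fraction of plus spins reaches $3/4$. The mean velocity is

$$v=L/(4\tau).\tag{3}$$

The mixing time $t_{\rm mix}$ is the time needed to come within total variation distance $1/4$ of equilibrium from every initial state.

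We set $\eta=T+\Delta(\ln L)^{3/4}$, $\kappa=\eta/\Delta$ and $\delta=e^{-\beta J}$, and assume throughout that

$$\eta\le\epsilon_0J.\tag{4}$$

This allows $\ln L$ up to a constant times $(J/\Delta)^{4/3}$. The letters $c,C$ denote positive numerical constants. The small numerical constant $\epsilon_0$ is chosen after all of them. Distances are in the maximum norm, and paths and clusters use nearest neighbours.

On a finite set $V$ with boundary condition $\xi$ and total field $f=h+\phi$, a configuration has weight $\exp\{\beta\sum_{x\in V}f_xS_x-2\beta Jn(S)\}$. Here $n(S)$ counts the broken bonds touching $V$. The partition function and Gibbs measure are $Z_V^\xi$ and $\pi_V^\xi$. We write $\partial A$ for the set of bonds leaving $A$, and $\|\phi\|=\max|\phi_x|$. Four elementary facts will be used.

(i) The Gibbs measure and the dynamics are stochastically increasing in the field and the boundary condition. The dynamics is also increasing in the initial state. In a Gibbs measure, increasing events are positively correlated (FKG).

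(ii) Changing the outer spins of $k$ boundary bonds changes weights by a factor at most $e^{2\beta Jk}$, and probabilities by a factor at most $e^{4\beta Jk}$.

(iii) For disjoint sets, $Z_A^\pm Z_{A'}^\pm\le Z_{A\cup A'}^\pm$, because gluing does not increase the number of broken bonds.

(iv) Let $\chi_x=1-h_x^2/\Delta^2$ and $|g|\le\Delta/4$. The density of $h_x+g\chi_x$ relative to that of $h_x$ is within $4|g|/\Delta$ of 1, so the relative entropy is at most $16g^2/\Delta^2$. Consider a procedure that reads at most $k$ fields, possibly chosen adaptively. By the chain rule and Pinsker's inequality, this shift changes the law of its outcome by at most $3|g|\sqrt k/\Delta$ in total variation.

## Rigorous bounds

We begin with the field-velocity relation.

**Theorem 1.** *Assume Eq. (4) and*

$$\frac{\eta\ln L}{\epsilon_0L}\le H\le\frac{\epsilon_0\Delta^2}{\kappa^2J\ln L}.\tag{5}$$

*With probability at least $1-1/L$ over the disorder,*

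$$\frac{c}{\kappa^2}\,\frac{\Delta^2}{H}\le T\ln\frac1v\le C\kappa^2\,\frac{\Delta^2}{H}.\tag{6}$$

Between two fields $H_1<H_2$ in this range, the slope of $\ln[T\ln(1/v)]$ against $\ln(1/H)$ is therefore

$$\mu=1+O\!\left(\frac{\ln(2\kappa)}{\ln(H_2/H_1)}\right).\tag{7}$$

Take any $T\le\epsilon_0J/2$, the largest allowed $L$, and the two ends of the range (5). The error in Eq. (7) is then $O[(\Delta/J)^{4/3}\ln(J/\Delta)]$, which vanishes as the disorder weakens. For $T\le\Delta$, Eq. (6) also determines the amplitude $\Delta^2$ up to a factor $C(\ln L)^{3/2}$.

We first establish equilibrium estimates, then construct obstacles that hold the wall, and finally show how the wall passes them. The hypotheses of both theorems of this paper force $L\ge1/\epsilon_0$, so $L$ is large.

### Droplets and walls

A set $A$ bounded by one dual circuit is a *plus droplet* if every bond of $\partial A$ has a plus spin inside and a minus spin outside. Minus droplets are defined likewise. A cluster that touches no boundary spin of its own sign becomes a droplet when its holes are filled. At most $C^l$ such shapes with $|\partial A|=l$ contain a given site. If the spins of $A$ are free, then conditionally on all spins outside $A$,

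$$\pi(A\text{ is a }\pm\text{ droplet})\le e^{-2\beta J|\partial A|}\,Z_A^\pm/Z_A^\mp.\tag{8}$$

**Lemma 1.** *Let $\Lambda=[-L,2L]^2$. On an event $\mathcal G$ of probability at least $1-L^{-2}$, every $A\subset\Lambda$ satisfies $T|\ln[Z_A^+(h)/Z_A^-(h)]|\le C\eta|\partial A|$.*

*Proof.* Following Ref. [12], let $h^A$ be $h$ with its sign reversed on $A$, and put

$$\Phi_A(h)=T\ln[Z_\Lambda^+(h^A)/Z_\Lambda^+(h)].$$

Given the fields outside $A\triangle A'$, the difference $\Phi_A-\Phi_{A'}$ is odd in the remaining fields. It changes by at most $4\Delta$ when one of them changes. By McDiarmid's inequality, it is sub-Gaussian with scale $C\Delta|A\triangle A'|^{1/2}$.

We use two published results. First, for independent standard Gaussians $\gamma_x$,

$$\mathbb E\max_{\emptyset\ne A\subset\Lambda}\frac{|\sum_{x\in A}\gamma_x|}{|\partial A|}\le C(\ln L)^{3/4}.$$

This is proved for connected sets in Ref. [11], following Refs. [18,19], and extends to all sets by summing over components. Second, suppose a process has sub-Gaussian increments in the canonical metric of a centred Gaussian process $X$. Then its oscillation is at most $C(\mathbb E\sup X+u\,{\rm diam})$ with probability at least $1-2e^{-u^2}$, where diam is the diameter in that metric [19].

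Apply these results to each class $\{A:|\partial A|\le2^k\}$, whose diameter in the metric $|A\triangle A'|^{1/2}$ is at most $2^k$. Take $u=3\sqrt{\ln L}$, and use the fields $th$ with $t$ in a grid of spacing $L^{-2}$ in $[0,1]$. Since $|\partial_t\Phi_A(th)|\le2\Delta|\Lambda|$, with probability at least $1-L^{-3}$ we obtain

$$\Phi_A(th)\le C\Delta(\ln L)^{3/4}|\partial A|\quad\text{for all }A\subset\Lambda,\ t\in[0,1].$$

Let $p(t)=\max_x\pi^+_\Lambda(S_x=-1)$ in the field $th$, and suppose $p(t)\le1/2$. By FKG, all outer neighbours of $A$ are plus with probability at least $2^{-|\partial A|}$. Reversing the field on $A$ multiplies the weight of this event by $Z_A^-/Z_A^+$. Hence

$$Z_A^-/Z_A^+\le2^{|\partial A|}e^{\beta\Phi_A(th)}\le e^{C\beta\eta|\partial A|}.\tag{9}$$

Summing Eq. (8) now gives $p(t)\le\delta<1/2$. At $t=0$ the ratio in Eq. (9) is 1, so $p(0)\le\delta$. By continuity, $p(t)\le\delta$ on all of $[0,1]$, and Eq. (9) holds at $t=1$. The opposite inequality follows on replacing $h$ by $-h$. ∎

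All thermal estimates below are made on $\mathcal G$. Note that

$$\partial_{\phi_x}T\ln(Z_A^+/Z_A^-)=\langle S_x\rangle_A^+-\langle S_x\rangle_A^-\in[0,2].\tag{10}$$

If $A$ fits in a square of side $r$, then $|A|\le r|\partial A|/4$. In the field $h+\phi$ this gives

$$T|\ln(Z_A^+/Z_A^-)|\le(C\eta+r\|\phi\|/2)|\partial A|.\tag{11}$$

**Lemma 2.** *Let $A\subset\Lambda$ consist of free spins and fit in a square of side $r$, with $r\|\phi\|\le J$. Conditionally on the outside spins, $A$ is a droplet of a given sign with probability at most $e^{-\beta J|\partial A|}$. For plus droplets the bound survives conditioning on a decreasing event, such as freezing some spins at minus. For minus droplets with $\phi\ge0$, no restriction on $r$ is needed. In each case, a given site lies in such a droplet of diameter at least $d$ with probability at most $\delta^{d+1}$.*

*Proof.* Combine Eqs. (8), (10) and (11). With the outside spins fixed, being a plus droplet is an increasing event, so FKG handles the conditioning. For the last claim, sum over $|\partial A|\ge2d+4$. ∎

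We next separate the wall from the thermal droplets. Let $V\subset\Lambda$ lie in a square of side $r\le2L$. Suppose it is bounded by a dual circuit, the *frame*, of length at most $4r$. The boundary condition is arbitrary. Fix an integer $w\ge\ln L$. Some $w\times w$ *cells* of $V$, not adjacent to plus boundary spins, may be frozen at minus. The set of free sites is $\Gamma$.

Draw the broken bonds as dual edges. Call a connected component *small* if it avoids the frame and has diameter less than $w$. Erasing the small components, by flipping the spins they bound, turns $S$ into a configuration $\sigma$. The remaining broken bonds form the *wall* $\gamma$. Put $P=\{\sigma=+1\}$ and $M=\{\sigma=-1\}$.

A small component cannot surround a frozen cell, a part of $\gamma$, or a part of the frame. Therefore $S=\sigma$ on frozen cells, next to $\gamma$ and the frame, and along any constant-sign path that starts next to the frame.

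**Lemma 3.** *The total weight of configurations with $|\gamma|=l$ is at most*

$$Z_\Gamma^-\exp\{-2\beta Jl+C\beta(\eta+r\|\phi\|)(l+r)\}.\tag{12}$$

*If nothing is frozen and $\phi=H\in[0,J/r]$, the weight of those with $|\gamma|=l$ and $|M|\ge u$ is at most*

$$Z_V^+\exp\{-2\beta Jl-\beta Hu+C\beta\eta(l+r)\}.\tag{13}$$

*Proof.* Since $S=\sigma$ along the borders of $P$ and $M$, the configurations with a given $\sigma$ have weight at most $e^{-2\beta Jl}Z_P^+Z_{M\cap\Gamma}^-$. Both $|\partial P|$ and $|\partial M|$ are at most $l+4r$.

For Eq. (12), apply Eq. (11) to $P$ and then fact (iii). For Eq. (13), apply Lemma 1 to $M$, integrate Eq. (10) from $0$ to $H$, and use (iii). The integrand is at least $2-4\delta\ge1$ per site, by Lemma 2 and comparison with an enclosing square.

It remains to count walls. The components attached to the frame form, together with the frame, a connected set of at most $l+4r$ edges. There are at most $l/w$ other components, each with at most $r^2$ starting points. Since $w\ge\ln L$, there are at most $C^{l+r}$ walls. This factor is absorbed because $\beta\eta\ge1$. ∎

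Now let $V$ be a *box* $\{1,\dots,r\}^2$ with the corner boundary condition. Every row and column contains an odd number of bonds of $\gamma$, so $|\gamma|\ge2r$. By (ii), $Z_\Gamma^b\ge e^{-4\beta Jr}Z_\Gamma^-$. If nothing is frozen, also $Z_V^b\ge e^{-4\beta Jr}Z_V^+$. Put $a=1/100$. Whenever $r\|\phi\|\le C\eta$, Eq. (12) yields

$$\pi_\Gamma^b\big(|\gamma|\ge(2+a/2)r\big)\le e^{-c\beta Jr},\qquad\langle|\gamma|\rangle\le3r.\tag{14}$$

We need one geometric fact. Let $r$ be a multiple of 200. If $P$ contains a path from the left or bottom side to a site with both coordinates above $ar$, then

$$|P|>a^2r^2/8\quad\text{or}\quad|\gamma|\ge(2+a/2)r.\tag{15}$$

Indeed, the final part of the path has both coordinates above $ar/2$ and meets at least $ar/2$ rows or columns, say columns. Such a column with only one bond of $\gamma$ contains more than $ar/2$ sites of $P$. If $|P|\le a^2r^2/8$, at least $ar/4$ of these columns must therefore contain three or more bonds.

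### Pinning in one box

Let $r=Nw$, with $N$ a multiple of 200, and divide the box into $N^2$ cells. Two cells are *near* if their indices differ by at most 2 in each direction. The free set $\Gamma$ is a union of cells containing $\Gamma_0$, the first two rows and first two columns of cells. The *density* of a cell is its mean fraction of plus spins under $\pi_\Gamma^b$.

Put $\rho=10^{-3}$ and $f=h+\eta/r$. Call $\Gamma$ *stable* if, in the field $f$, every cell near a frozen cell has density below $\rho$. Call the box *good* if it has a stable set contained in $\{\min(x_1,x_2)\le r/10\}$. This event depends only on the fields in the box.

**Lemma 4.** *For each $\alpha\in(0,1)$ there is a constant $C_\alpha$ with the following property. If $N\ge C_\alpha\kappa^2$, $w\ge\ln L$, $r\le2L$ and $\epsilon_0$ is small enough, the box is good with probability at least $1-\alpha$.*

*Proof.* **Step 1: the available free energy.** Define

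$$W(\Gamma,f)=T\ln(Z_\Gamma^b/Z_\Gamma^-)+4Jr.$$

The ratio equals $\langle\exp(2\beta J\sum S_x)\rangle_\Gamma^-$, where the sum runs over the inner ends of the $2r$ bonds to the plus boundary. Thus $W$ increases with $\Gamma$. By (ii) and Eq. (12),

$$0\le W(\Gamma,f)\le C_1\eta r.\tag{16}$$

**Step 2: the front occupies few cells.** Consider any field with $r\|\phi\|\le C\eta$. If $S_x\ne\sigma_x$, the cluster of $x$ lies inside a small component, so $x$ belongs to a droplet of free spins. By Lemma 2, the density of a cell therefore differs by at most $2\delta$ from its mean fraction $\bar\rho$ of sites in $P$.

A bond of $\gamma$ lies on at most $w$ straight lattice segments of length $w$. Summing over pairs of cells with a common side, and using Eq. (14), we get

$$\sum|\bar\rho-\bar\rho'|\le\langle|\gamma|\rangle/w\le3N.$$

Suppose a cell of density below $\rho/2$ is near one of density at least $\rho$. Then $\bar\rho$ varies by at least $\rho/4$ along at most four steps from it. There are consequently at most $C_2N$ such cells, with $C_2$ a numerical integer. Put $m=2C_2N$.

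**Step 3: exploration.** A *run* in a given field starts from a free set and repeats the following operation. If some frozen cell is near a cell of density at least $\rho$, release the first such cell in a fixed order, and recompute the densities. The run *succeeds* once it has released $m$ cells. It *stalls* if no cell can be released before then. A run reads only the fields of free cells.

Put $g=\lambda\eta/r$, with a constant $\lambda\ge1$ to be chosen. Starting from $\Gamma_k$, perform two runs. The *true* run uses $f$. The *lowered* run uses the field $f'$ that equals $f$ on $\Gamma_k$ and $f-g\chi$ elsewhere. Let $\Gamma_{k+1}$ be the union of the two resulting sets. Perform $n=\lfloor a^2N^2/(32m)\rfloor$ such rounds, whatever their outcomes. For large $C_\alpha$,

$$|\Gamma_n|\le(4N+2nm)w^2\le a^2r^2/8.\tag{17}$$

Given the earlier rounds, the fields outside $\Gamma_k$ are still independent and uniform. By (iv), the two success probabilities in each round differ by at most

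$$3gw\sqrt m/\Delta=3\lambda\kappa\sqrt{2C_2/N}.\tag{18}$$

This estimate involves no conditioning on $\mathcal G$.

**Step 4: each lowered success raises $W$.** Let $\mathcal R$ be the event that every cell has at most $\rho w^2/8$ sites with $\chi_x<\rho/16$. Since $\mathbb P(\chi_x<u)\le u$, Hoeffding's inequality gives $\mathbb P(\mathcal R^c)\le N^2e^{-cw^2}$. We may thus assume that $\mathcal G\cap\mathcal R$ has probability at least $1-\alpha/4$.

On $\mathcal G\cap\mathcal R$, suppose a lowered run succeeds and ends at $\Gamma'$. Densities increase as cells are released, so every released cell is still near a cell of density at least $\rho$. By Step 2, at least $m/2$ released cells have density at least $\rho/2$.

Now raise $f'$ linearly to $f$. Along this interpolation,

$$\partial W/\partial f_x=2[\pi_{\Gamma'}^b(S_x=+1)-\pi_{\Gamma'}^-(S_x=+1)]\ge0.$$

On each of those $m/2$ cells, the bracket has average at least $\rho/2-\delta\ge\rho/4$. Its sum over the cell with weights $\chi_x$ is therefore at least $(\rho/16)(\rho/8)w^2$. Moreover, $W(\Gamma',f')\ge W(\Gamma_k,f')=W(\Gamma_k,f)$. It follows that

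$$W(\Gamma_{k+1},f)\ge W(\Gamma',f)\ge W(\Gamma_k,f)+c_1gmw^2.\tag{19}$$

By Eq. (16), the number of lowered successes is at most $C_1N^2/(c_1\lambda m)\le Cn/\lambda$, where $C$ does not depend on $\lambda$.

**Step 5: some true run stalls.** Choose $\lambda$ so that this number is at most $\alpha n/4$. Then choose $C_\alpha$ so that Eq. (18) is at most $\alpha/4$. Allowing for the failure of $\mathcal G\cap\mathcal R$, the expected number of true successes is at most $3\alpha n/4$. With probability at least $1-\alpha$, therefore, $\mathcal G$ holds and some true run stalls. Its final set is stable.

It remains to locate this set. At every stage $|P|\le|\Gamma_n|$. By Eqs. (14), (15), (17) and Lemma 2, a site with both coordinates above $ar$ is plus with probability at most $\delta+e^{-c\beta Jr}<\rho$. Hence all released cells lie in $\{\min(x_1,x_2)\le ar+3w\}$, and $ar+3w\le r/10$. ∎

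Stability implies an exponential estimate. Let $\Gamma$ be stable, let $H\le\eta/(2r)$, and let $x$ be within distance $w$ of a frozen cell. Let $E_x$ be the event that a plus path from $x$ reaches distance $w/5$. In the field $h+H$,

$$\pi_\Gamma^b(E_x)\le(w+1)e^{-\beta U},\qquad U=\rho\eta w^2/r.\tag{20}$$

To prove this, extend the configuration by minus above and to the right of the box. Let $n_+$ count the plus spins in $x+[-w,w]^2$. This square meets at most nine cells, all near a frozen cell, so $\langle n_+\rangle_f\le9\rho w^2$. Lowering $f$ by $\eta/(2r)$ in the square tilts the measure by $e^{-\beta\eta n_+/r}$, and the resulting field is still at least $h+H$. Monotonicity and Jensen's inequality give

$$\pi_\Gamma^b(n_+>10\rho w^2)\le e^{-10\beta U}\big/\langle e^{-\beta\eta n_+/r}\rangle_f\le e^{-\beta U}.$$

If instead $n_+\le10\rho w^2$, one of the rings $|y-x|=s$ with $w/2<s\le w$ has at most $20\rho w$ plus spins. Given such a ring, fact (ii) and Lemma 2 bound the probability of $E_x$ by

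$$e^{80\rho\beta Jw}e^{-\beta Jw/5}\le e^{-\beta U}.$$

Summing over the rings proves Eq. (20).

### Lower bound on the crossing time

Fix a small numerical $\alpha$. Let $N$ be the least multiple of 200 above $C_\alpha\kappa^2$, and put $w=\lfloor\eta/(2HN)\rfloor$. By Eq. (5),

$$w\ge\ln L,\qquad \frac{\eta}{4H}\le r\le\frac{\eta}{2H}\le\frac{\epsilon_0L}{\ln L},\qquad U\ge\frac{c\Delta^2}{\kappa^2H}.\tag{21}$$

Consider the boxes translated by $z(i,k)=(0,L)+i(r/2,-r/2)+k(r/4,r/4)$. The events that they are good have a bounded range of dependence in $(i,k)$. They therefore dominate independent site percolation with a parameter that tends to 1 as $\alpha\to0$ [20].

For a parameter close to 1, the Lipschitz percolation theorem [21] provides heights $k_i\ge0$ with $|k_{i+1}-k_i|\le1$, such that every $(i,k_i)$ is open and $\mathbb P(k_i>u)\le Ce^{-cu}$. Thus, with probability at least $1-L^{-2}$, there are good boxes at $z_i=z(i,k_i)$ for $0\le i\le\lceil2L/r\rceil$, with all $k_i\le L/(20r)$.

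Let $\Gamma^{(i)}$ be their stable sets, and define the region protected by these obstacles:

$$K=\bigcup_i\Big[\big(z_i+[1,\infty)^2\big)\setminus\Gamma^{(i)}\Big].$$

All sites of $K$ satisfy $x_1+x_2>L+4w$. The set $K$ contains each quadrant $z_i+(r/10,\infty)^2$. It therefore contains all sites of $Q$ with $x_1+x_2\ge1.1L$, which make up at least $40\%$ of the sample.

Moreover, every $x\in Q\setminus K$ within distance $w$ of $K$ is within distance $w$ of a frozen cell of one of the boxes. To see this, note that $z_{i-1}-z_i=(-u,u')$ with $u,u'\in[r/4,3r/4]$. The part of $z_i+[1,\infty)^2$ above box $i$ thus lies, together with its $w$-neighbourhood, in $z_{i-1}+(r/10,\infty)^2\subset K$. The part to the right of box $i$ is covered by $z_{i+1}$ in the same way. At the two ends of the chain, the uncovered parts are farther than $w$ from $Q$.

Freeze the spins with $x_1+x_2\le L$ at plus, which only raises the dynamics. The initial state is now the minimal state. Let $\Omega$ be the decreasing event that every plus cluster meeting $K$ has diameter less than $w$. Let $\nu$ be the Gibbs measure of this system conditioned on $\Omega$.

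Suppose one flip leads out of $\Omega$. After the flip, a plus path starts in $K$ and reaches distance $w/2$ from its starting point. Removing the flipped site leaves at most two pieces. Before the flip, therefore, $E_x$ holds for some $x$ within distance $w$ of $K$. There are two cases.

* The cluster of $x$ meets $K$. It then has diameter between $w/5$ and $w$, and does not touch the plus boundary. By Lemma 2, this has $\nu$-probability at most $e^{-\beta Jw/5}\le e^{-\beta U}$.
* The cluster of $x$ avoids $K$. Condition on the spins in $K$, on the plus clusters meeting $K$, and on the minus neighbours of these clusters. This determines $\Omega$, and the remaining spins see only minus spins in the revealed set. In the box with a frozen cell within distance $w$ of $x$, they are dominated by $\pi^b_{\Gamma^{(i)}}$. Equation (20) applies.

The dynamics with exits from $\Omega$ suppressed is stationary under $\nu$. Its expected number of attempted exits up to time $t$ is at most $tL^4(w+2)e^{-\beta U}$. Until the first attempt, it agrees with the unrestricted dynamics started from $\nu$, which dominates ours.

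Lemma 2 gives $\nu(S_x=+1)\le\delta$ on $K$. For $t\le L^{-6}e^{\beta U}$, each spin of $K\cap Q$ is thus plus with probability at most $\delta+1/L$. The mean plus fraction stays below $3/4$, so

$$\tau\ge L^{-6}e^{\beta U}.\tag{22}$$

Equations (5) and (21) give $\beta U\ge c\ln L/\epsilon_0$, so the powers of $L$ are absorbed. This proves the first inequality of Eq. (6).

### Upper bound on the crossing time

For a length $r$, put $k_0=\eta r/J$. Consider $\pi_R^+$ for any rectangle $R\subset\Lambda$ and any $H\ge0$. The number $n_-$ of minus spins on a horizontal or vertical segment of at most $r$ sites satisfies

$$\pi_R^+(n_->k_0)\le e^{-\beta\eta r/2}.\tag{23}$$

Indeed, the outermost filled minus clusters are disjoint and non-adjacent, so their bounds in Lemma 2 multiply. Each covers at most $|\partial A|/2$ sites of the segment. Hence

$$\langle e^{\beta Jn_-}\rangle\le\prod_x\Big(1+\sum_{A\ni x}e^{-\beta J|\partial A|/2}\Big)\le(1+\delta)^r,$$

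and Markov's inequality gives Eq. (23).

**Lemma 5.** *Let $R\subset Q$ be a rectangle with sides at most $r\le L$, where $Hr\le J$ and $\eta r\ge J\ln L$. Suppose its boundary condition differs from $b$ in at most $2k_0$ spins. From any initial state, the dynamics is within total variation distance $e^{-\beta\eta r}$ of equilibrium after a time $t_0=e^{C\beta\eta r}$.*

*Proof.* We use canonical paths [22]. First take $\pi=\pi_R^b$. Let $\pi'$ be $\pi_R^+$ conditioned on having at most $k_0$ minus spins in each row. By Eq. (23), this condition has probability at least $1/2$.

Draw $S$ from $\pi$ and $S'$ from $\pi'$ independently. Replace $S$ by $S'$ one site at a time, going through the rows from the bottom and through each row from the left. At any stage, let $V$ be the set of replaced sites and $\xi$ its boundary condition.

The neighbours of $V$ in $R$ lie in two rows. By (ii), the marginal of $\pi'$ on $V$ is at most $e^{C\beta\eta r}\pi_V^+$.

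Let $q\le2r$ be the number of bonds from $V$ to minus spins of $\xi$. Each ends a row or column that begins at a plus boundary spin, so every wall in $V$ has length at least $q$. Equation (13) gives

$$Z_V^\xi\le Z_V^+e^{-2\beta Jq+C\beta\eta r}.$$

By (ii), each weight with boundary condition $\xi$ is at least $e^{-2\beta Jq}$ times the weight with the plus boundary condition. The terms proportional to $J$ cancel, leaving $\pi_V^+\le e^{C\beta\eta r}\pi_V^\xi$ pointwise.

Every intermediate configuration therefore has a law bounded by $e^{C\beta\eta r}\pi$. For any function $F$, we have ${\rm Var}_\pi F\le\langle[F(S)-F(S')]^2\rangle$. The Cauchy-Schwarz inequality along the path gives

$${\rm Var}_\pi F\le r^2e^{C\beta\eta r}\sum_x\big\langle[F(S^x)-F(S)]^2\big\rangle_\pi ,$$

where $S^x$ is $S$ flipped at $x$. By (ii), changing $2k_0$ boundary spins only changes $C$. All flip rates are at least $e^{-C\beta J}$, so the inverse spectral gap is at most $e^{C\beta\eta r}$. Since $\min\pi\ge e^{-C\beta Jr^2}$, the lemma follows. ∎

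Now choose $r$ to be a multiple of 200 with $C_0\eta\le Hr\le2C_0\eta$. By Eq. (5), $r\le L/100$ and $\eta r\ge J\ln L/\epsilon_0$. In a box with the corner boundary condition, let $\mathcal B$ be the event that a minus path joins the top or right side to the *inner square* $\{x_1,x_2\le(1-a)r\}$. Apply Eq. (15) to $M$, with the box rotated. For large $C_0$, Eqs. (13) and (14) give

$$\pi^b(\mathcal B)\le e^{-\beta r(a^2Hr/8-C\eta)}+e^{-c\beta Jr}\le e^{-9\beta\eta r}.\tag{24}$$

Freezing a part of the box at plus only decreases this probability.

We sweep the sample with such boxes. Put $e=((1-a)r,-ar)$ and $e'=(-ar,(1-a)r)$. Generation $n$ consists of the points $y=ie+je'$ with integers $i+j=n$ and both coordinates at most $L-nar$. Let $V_n$ be the set of $x\in Q$ with $x\le y$ coordinatewise for some such $y$. In particular, $V_0$ is empty.

For $n\ge1$, attach to $y$ the box $B_y=y+(-(1-a)r,ar]^2$. Both $y-e$ and $y-e'$ belong to generation $n-1$. The construction has three properties:

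* The left and bottom neighbours of $B_y\cap Q$ lie in $V_{n-1}$ or in the plus boundary.
* The boxes of generation $n$ are mutually non-adjacent and disjoint from $V_{n-1}$.
* Their inner squares, together with $V_{n-1}$, cover $V_n$.

Lower the initial state to all minus. The censoring inequality [23] states that, for this initial state, omitting updates according to a deterministic schedule lowers the law stochastically. In the $n$th time interval of length $t_0$, keep only the updates in the boxes of generation $n$.

We claim that after $n$ intervals the state dominates a sample $Y$ of $\pi_Q^+$ on $V_n$, up to an error probability $4e^{-\beta\eta r/2}$ for each box used.

Assume this for $n-1$. Lower the state to $Y$ on $V_{n-1}$ and to minus elsewhere. Up to the error in Eq. (23), each new box has at most $2k_0$ minus spins on its left and bottom boundaries. By Lemma 5, we may replace its final state by an equilibrium state. By (ii) and Eq. (24), $\mathcal B$ then has probability at most $e^{-\beta\eta r}$ in each box.

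Couple the resulting configuration $X$ monotonically below $Y$, conditionally on their common values in $V_{n-1}$. First reveal the sites outside the boxes. Then reveal the minus clusters of $X$ attached to the top and right sides, with their neighbours. These neighbours are plus in both configurations. The unrevealed sites have identical boundary conditions and can be coupled identically. Thus $X=Y$ on the inner squares unless $\mathcal B$ occurs, which proves the claim.

Taking $y$ to be the first multiple of $e+e'$ with coordinates at least $0.95L$, we find $V_n\supset[1,0.95L]^2$ for some $n\le3L/r$. At most $L^2$ boxes are used, so the total error is at most $1/L$. Each spin of $Y$ is plus with probability at least $1-\delta$. Therefore

$$\tau\le Le^{C\beta\eta r}\le\exp(C\beta\eta^2/H).$$

Since $\eta=\kappa\Delta$, this completes the proof of Theorem 1. ∎

### Zero-field exponents

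The same estimates determine $\psi$ and $\zeta$ without assuming any scaling law.

**Theorem 2.** *Let $H=0$. Assume Eq. (4) and $L\ge\kappa^3J\ln L/(\epsilon_0\Delta)$.*

*(a) With probability at least $0.99$ over the disorder,*

$$c\kappa^{-3}\Delta L\le T\ln t_{\rm mix}\le C\kappa\Delta L.\tag{25}$$

*(b) If also $T\le\Delta$, there is a side length $\ell\in[L/2,L]$ with the following property. In a square of side $\ell$ in equilibrium with the corner boundary condition, the plus clusters attached to the plus boundary cover on average at least one fifth of a band parallel to the diagonal, at distance at least $cL/\kappa^2$ ahead of it. The average is thermal and over the disorder.*

Part (a) gives $\psi=1$. Since a displacement cannot exceed $L$, part (b) gives $\zeta=1$. Both statements hold up to powers of $\kappa$, as in Eq. (7).

*Proof of (a).* The upper bound is Lemma 5 with $r=L$.

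For the lower bound, choose $N$ as before with $\alpha=10^{-3}$, and put $w=\lceil L/N\rceil$ and $r=Nw$. Use a single box with the same lower left corner as $Q$. If it is good, let $K$ be the union of its frozen cells. The argument leading to Eq. (22) applies to $Q$ with the all-minus initial state and no additional frozen spins. Up to time $L^{-6}e^{\beta U}$, the central spin is plus with probability at most $\delta+1/L$. Here $U=\rho\eta r/N^2\ge c\Delta L/\kappa^3$.

A rotation by $180^\circ$, with reversal of spins and fields, gives the opposite statement for the all-plus initial state. Both statements hold with probability at least $0.99$. The two laws are then at distance greater than $1/2$, so they cannot both be within $1/4$ of equilibrium.

*Proof of (b).* Let $s=\lfloor c_0L/\kappa^2\rfloor$, with $c_0$ small, and $n=\lfloor L/(2s)\rfloor$. For $0\le j\le n$, let $Q_j=\{js+1,\dots,L\}^2$, of side $\ell_j=L-js$. For $j<n$, put $R_j=Q_j\setminus Q_{j+1}$ and

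$$d_j=\mathbb E\,T\ln\frac{Z_{Q_j}^b}{Z_{Q_{j+1}}^bZ_{R_j}^+}+4Js.$$

On $\mathcal G$, fact (ii) and Eq. (13) give

$$0\le T\ln(Z_{Q_j}^b/Z_{Q_j}^+)+4J\ell_j\le C\eta L.$$

Next, require both ends of every bond between the pieces $R_0,\dots,R_{n-1},Q_n$ to be plus. By FKG and Lemma 2,

$$(1-\delta)^{4nL}Z_Q^+\le Z_{Q_n}^+\prod_jZ_{R_j}^+.$$

Here $\delta n\le1$, since $\delta\le e^{-J/\Delta}$ and $\kappa\le J/\Delta$. The random quantity whose mean is $\sum d_j$ is always at most $C\eta L^2$, so $\mathcal G^c$ contributes at most $C\eta$. Summing, we find $\sum d_j\le C\eta L$. Hence $d_j\le C\eta s$ for some $j$, with $C$ independent of $c_0$.

Let $D$ be the set of sites of $Q_{j+1}$ at which $x_1+x_2$ differs by at most $s/2$ from its value on the diagonal of $Q_{j+1}$. This band has $|D|\ge sL/4$, and lies at distance at least $s/4$ ahead of the diagonal of $Q_j$. Put $h'=h+g\chi$ on $D$ and $h'=h$ elsewhere, where $g=\Delta/(100\sqrt{|D|})$.

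In $Q_{j+1}$, reflect across the diagonal and reverse all spins and fields. This symmetry shows that $\sum_{x\in D}\mathbb E[\chi_x\langle S_x\rangle_h]=0$. By convexity, replacing $h$ by $h'$ does not decrease $\mathbb E\ln Z_{Q_{j+1}}^b$. Gluing as in (iii) gives, in any field,

$$Z_{Q_j}^b\ge e^{-4\beta Js}Z_{R_j}^+Z_{Q_{j+1}}^b.$$

Combining these facts, and using convexity once more in $Q_j$, we obtain

$$-d_j\le\mathbb E\,T\ln\frac{Z_{Q_j}^b(h')}{Z_{Q_j}^b(h)}\le g\sum_{x\in D}\mathbb E[\chi_x\langle S_x\rangle_{h'}]\le g|D|\Big(2p'-\frac23\Big).$$

Here $p'$ is the mean plus fraction of $D$ in the field $h'$, and we used $0\le\chi_x\le1$ and $\mathbb E\chi_x=2/3$.

For small $c_0$, we have $d_j/(g|D|)\le C\kappa\sqrt{s/L}\le0.1$. By (iv), the mean plus fraction in the original field is at least $1/3-0.05-0.03>1/4$. Plus droplets account for at most $\delta+L^{-2}$ of it. This leaves at least $1/5$ for the clusters attached to the boundary. ∎

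Table 1 compares the exponents. Our values satisfy $\mu=\psi/(2-\zeta)$ and $\psi=2\zeta-1$.

| | $\mu$ | $\psi$ | $\zeta$ |
|---|---|---|---|
| QEW prediction [3] | 1 | 1 | 1 |
| DRFIM simulation, $\Delta=1.2J$ [8] | 0.95–1.02 | 0.98–1.05 | 1.03 |
| DRFIM simulation, $\Delta=0.5J$ [8] | 0.59–0.63 | 0.65–0.69 | 0.85 |
| DRFIM at weak disorder, Theorems 1 and 2 | 1 | 1 | 1 |

*Table 1. Creep, energy barrier and roughness exponents.*

## Conclusion

We have proved the creep law for the two-dimensional DRFIM at low temperature and weak disorder, with barrier $\Delta^2/H$ up to the factors in Eq. (6). The three exponents $\mu$, $\psi$ and $\zeta$ were obtained separately, and all equal 1. The theorems apply where overhangs are most strongly suppressed, so their rarity does not by itself produce a new universality class.

The constant $\epsilon_0$ is small, and the theorems do not reach the particular parameters $\Delta=0.5J$, $L=256$ of Ref. [8]. They suggest, but do not prove, that the values measured there are effective exponents. The range of fields is finite for each $\Delta$, because the phases themselves break up at large sizes. Whether the powers of $\kappa$ can be removed remains open.

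## References

[1] S. Lemerle et al., Phys. Rev. Lett. **80** (1998) 849.

[2] E. E. Ferrero, L. Foini, T. Giamarchi, A. B. Kolton and A. Rosso, Annu. Rev. Condens. Matter Phys. **12** (2021) 111.

[3] P. Chauve, T. Giamarchi and P. Le Doussal, Phys. Rev. B **62** (2000) 6241.

[4] J. Villain, Phys. Rev. Lett. **52** (1984) 1543; G. Grinstein and J. F. Fernandez, Phys. Rev. B **29** (1984) 6389.

[5] B. Drossel and M. Kardar, arXiv:cond-mat/9508024.

[6] G. Russo, E. E. Ferrero, A. B. Kolton, A. Rosso and D. Vandembroucq, arXiv:2604.17600.

[7] L. Roters, S. Lübeck and K. D. Usadel, arXiv:cond-mat/0012509.

[8] R. H. Dong, B. Zheng and N. J. Zhou, arXiv:1209.2301.

[9] N. J. Zhou and B. Zheng, arXiv:1401.1314.

[10] M. Aizenman and J. Wehr, Commun. Math. Phys. **130** (1990) 489.

[11] J. Ding and M. Wirth, arXiv:2011.08768.

[12] J. Ding and Z. Zhuang, arXiv:2110.04531.

[13] F. Otto, M. Palmieri and C. Wagner, arXiv:2503.12471; T. Ried and C. Wagner, arXiv:2412.17625.

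[14] A. El Alaoui, R. Eldan, R. Gheissari and A. Piana, arXiv:2311.06171.

[15] N. Dirr, P. W. Dondl and M. Scheutzow, Interfaces Free Bound. **13** (2011) 411.

[16] J. T. Chayes, L. Chayes, D. S. Fisher and T. Spencer, Phys. Rev. Lett. **57** (1986) 2999.

[17] F. Martinelli and F. L. Toninelli, arXiv:0905.3040.

[18] T. Leighton and P. Shor, Combinatorica **9** (1989) 161.

[19] M. Talagrand, *Upper and Lower Bounds for Stochastic Processes* (Springer, 2014).

[20] T. M. Liggett, R. H. Schonmann and A. M. Stacey, Ann. Probab. **25** (1997) 71.

[21] N. Dirr, P. W. Dondl, G. R. Grimmett, A. E. Holroyd and M. Scheutzow, Electron. Commun. Probab. **15** (2010) 14; G. R. Grimmett and A. E. Holroyd, arXiv:1007.3762.

[22] M. Jerrum and A. Sinclair, SIAM J. Comput. **18** (1989) 1149.

[23] Y. Peres and P. Winkler, arXiv:1112.0603.
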